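\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\head}[1]{\bigskip\noindent\textsc{#1}\par\medskip}
\newcommand{\stmt}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\medskip\noindent\emph{Proof.} }
\newcommand{\done}{\hfill$\blacksquare$\par\medskip}

\begin{document}
\begin{center}
{\LARGE\textsc{flows near polynomial singular points}}\\[2mm]
{\large The topological classification is not Borel}\\[2mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
It is proved that the topological classification of isolated singular points of polynomial vector fields contains the classification of all germs of finite-dimensional compact sets. For each $m\ge2$ we construct a one-parameter polynomial family $X_c$ on $\R^{6m+11}$, vanishing only at the origin, and a Borel map $K\mapsto c(K)$ on the compact sets $0\in K\subset\R^m$, such that $X_{c(K)}$ and $X_{c(K')}$ are topologically equivalent at the origin exactly when the germs $(K,0)$ and $(K',0)$ are homeomorphic (Theorem 1). Hence, already in dimension $23$, topological equivalence within a one-parameter family is not a Borel relation, and is not Borel reducible to any action of a Polish group. The conjugacy problem for the homeomorphisms of any compact manifold embeds in such a family. For integer coefficients, in a fixed dimension and degree, equivalence is $\Sigma^1_1$-complete (Theorem 2). The flows have no recurrence outside the singular point.

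\medskip\noindent\emph{keywords:} non-hyperbolic singular points, polynomial vector fields, topological equivalence, Borel reducibility, non-Hausdorff orbit spaces.
\end{abstract}

\noindent\textsc{CONTENTS.}\\
1. Introduction.\\
2. Definitions and basic results.\\
3. Presentation of the main result. Corollaries.\\
4. Special orbital structures.\\
5. Lemmas.\\
6. The main theorem.\\
7. Realizations. Proofs of Theorems 1 and 2.\\
8. Two topological lemmas. Proof of Lemma 3.

\head{1. INTRODUCTION.}

The theorem of Ura, Kimura and Bhatia sorts the behaviour of a continuous flow near a compact invariant set into four cases. For connected phase spaces Teixeira \cite{T} refined these to twenty eight, with non-hyperbolic singular points as a principal application. One would like to know whether such refinements can end in a complete set of topological invariants.

For smooth vector fields, Teixeira observes that flat singular points in the plane already have a continuum of topological types, all with the same Taylor series. It is natural to expect better of polynomial fields. A field of bounded degree is described by finitely many numbers, and algebraic sets of bounded degree in $\R^N$ have only finitely many local topological types \cite{Ha}.

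Several obstacles are known. Arnol'd \cite{A} and Il'yashenko \cite{I} showed that singular points cannot be classified topologically by algebraic, respectively analytic, conditions on their jets. Korda \cite{Ko} recently proved Arnol'd's conjecture that Lyapunov stability of polynomial vector fields is algorithmically undecidable. These theorems leave room for a complete classification by a sequence of moduli, a graph or a group, obtained from the field through limiting processes.

Descriptive set theory can exclude classifications of that kind. Foreman, Rudolph and Weiss \cite{FRW} proved that isomorphism of ergodic transformations is not a Borel relation. Foreman and Gorodetski \cite{FG} proved the same for topological conjugacy of smooth diffeomorphisms in dimension at least five; see also \cite{Pe}. Those constructions take place in infinite-dimensional spaces of systems and use infinitely many independent choices. To our knowledge, no such theorem was known for a finite-dimensional family of differential equations.

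We show that one real coefficient is enough:

\medskip\noindent\emph{There is a one-parameter family of polynomial vector fields on $\R^{23}$, each vanishing only at the origin, in which topological equivalence at the origin is not Borel, and is not Borel reducible to the orbit relation of any Polish group action.}
\medskip

Thus real numbers, countable structures and compact metric spaces all fail as Borel complete invariants. The second assertion is stronger than anything that can hold for conjugacy on a compact manifold, which is itself an orbit relation. Moreover, every member of the family lies in one of the simplest of Teixeira's cases: the singular point is isolated from minimal sets and stagnant, and no orbit of infinite height lies near it.

The idea is as follows. The digits of the coefficient store a sequence of points, which a system of oscillators reads. Two algebraic families of orbits are cut, one before the reading and one after it. The orbits that are cut twice accumulate on a prescribed closed set. The harder part is to prove that fields storing different digits can be equivalent, which requires control of every orbit. Lemma 4 provides an explicit global normal form, and Lemma 1 shows that the coefficient then matters only through a zero set.

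Some ingredients are borrowed. Sines were used to detect integers by Richardson \cite{R}, and rapid oscillation to store information in universal differential equations by Boshernitzan \cite{Bo} and by Bournez and Pouly \cite{BP}. Our cutting device is a parametrized form of Broughton's polynomial $x+x^2y$ \cite{Br}. Inseparable orbits as invariants go back to Kaplan and to Haefliger and Reeb \cite{HR}. Lemmas 5 and 6 are classical \cite{Kl,P}, and the coding of a relation by accumulating isolated pieces follows Zielinski \cite{Zi}.

Section 2 fixes the language. Section 3 states Theorems 1 and 2 and proves the corollaries. Section 4 introduces the model flows and Section 5 the lemmas about them. Section 6 proves the general result, Theorem 3, from which Theorems 1 and 2 are derived in Section 7. One topological lemma is postponed to Section 8.

\head{2. DEFINITIONS AND BASIC RESULTS.}

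\stmt{Definition.} Two vector fields vanishing at $0\in\R^N$ are \emph{topologically equivalent}, written $X\sim X'$, if some homeomorphism between open neighbourhoods of $0$ fixes $0$ and maps maximal orbit segments onto maximal orbit segments, respecting the direction of time. Using the added point of the one-point compactification in place of $0$, we define \emph{equivalence at infinity} for flows on non-compact manifolds.

Let $\iota(x)=x/|x|^2$. If $V$ is a polynomial field of degree at most $d$ with no zeros, then
\[
V^\iota(x)=|x|^{2d}\,\big(|x|^2\,\mathrm{Id}-2xx^{T}\big)\,V(\iota(x))
\]
is a polynomial field vanishing only at $0$, and is a positive multiple of $\iota_*V$ elsewhere. So $V^\iota\sim V'^\iota$ iff $V$ and $V'$ are equivalent at infinity.

\stmt{Definition.} Closed sets $Y,Y'$ in a Euclidean space are \emph{homeomorphic at infinity}, written $Y\approx Y'$, if there are homeomorphic closed subsets $F\subset Y$, $F'\subset Y'$ with $Y\setminus F$ and $Y'\setminus F'$ bounded.

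Let $\mathcal K_m$ be the space of compact sets $0\in K\subset\R^m$, with the Hausdorff metric. For $K\in\mathcal K_m$ the set $K^\iota=\iota(K\setminus\{0\})$ is closed. The germs $(K,0)$ and $(K',0)$ are homeomorphic iff $K^\iota\approx K'^\iota$.

\stmt{Definition.} A \emph{trigonometric set} of type $(l,m,r)$ is a set
\[
E=\big\{(a,y)\in\R^l\times\R^m:\ G\big(a,y,e^{i\omega_1(a)},\dots,e^{i\omega_r(a)}\big)=0\big\},
\]
where $\omega_1,\dots,\omega_r$ are real polynomials and $G\ge0$ is a real polynomial on $\R^l\times\R^m\times\C^r$. By summing squares, any finite system of polynomial equations in $a$, $y$, $\cos\omega_j$, $\sin\omega_j$ defines such a set. In a \emph{trigonometric family} $E_c$, the polynomials $G$ and $\omega_j$ also depend polynomially on $c\in\R$.

The set $E$ is \emph{sparse} if $y$ is unbounded on $E$ and only finitely many points of $E$ lie over each bounded set of values of $a$. Its \emph{limit set} $\Lim E$ is the closed set of all limits of convergent sequences $y_j$ with $(a_j,y_j)\in E$ and $|a_j|\to\infty$.

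\stmt{Definition.} An equivalence relation $\mathcal E$ on a standard Borel space is \emph{Borel reducible} to another, $\mathcal F$, if some Borel map $\Phi$ satisfies $x\,\mathcal E\,x'\Leftrightarrow\Phi(x)\,\mathcal F\,\Phi(x')$. The relation $E_1$ identifies two sequences of points of the Cantor set when they agree from some index on.

\medskip
Besides invariance of domain and Tietze's theorem, we use four published results. They are needed only for the corollaries and for Theorem 2.
\begin{itemize}
\item[(FS)] Isomorphism of countable graphs is not Borel, and is Borel reducible to isomorphism of linear orders on $\N$ \cite{FS}.
\item[(KL)] $E_1$ is not Borel reducible to the orbit relation of any Borel action of a Polish group \cite{KL}.
\item[(GK)] There are uniformly computable linear orders $\prec_k$ on $\N$ such that the set of pairs $(k,k')$ with $\prec_k$ isomorphic to $\prec_{k'}$ is $\Sigma^1_1$-complete \cite{GK}.
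\item[(M)] Every computably enumerable subset of $\Z^n$ is a projection of the set of integer zeros of an integer polynomial \cite{M}.
\end{itemize}

\head{3. PRESENTATION OF THE MAIN RESULT. COROLLARIES.}

A \emph{polynomial family} $X_c$, $c\in\R$, is a vector field whose components are polynomials in the coordinates and in $c$. In particular its degree is bounded.

\stmt{Theorem 1.} \emph{Let $m\ge2$ and $N\ge6m+11$. There are a polynomial family $X_c$ on $\R^N$ and a Borel map $K\mapsto c(K)$ from $\mathcal K_m$ to $[0,1]$ such that:}

a) \emph{each $X_c$ vanishes only at the origin, and all its bounded half-orbits tend to the origin;}

b) \emph{$X_{c(K)}\sim X_{c(K')}$ iff the germs $(K,0)$ and $(K',0)$ are homeomorphic.}

\stmt{Theorem 2.} \emph{For some $N$ there is a polynomial family $X_c$ on $\R^N$ with integer coefficients, satisfying} a) \emph{above, such that}
\[
\{(k,k')\in\N^2:\ X_k\sim X_{k'}\}
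\]
\emph{is $\Sigma^1_1$-complete. In particular no algorithm decides topological equivalence in this family, even with a hyperarithmetical oracle.}

\medskip
Two simple constructions turn Theorem 1 into statements about classification.

\medskip\noindent\emph{Rows.} For continua $Q_1,Q_2,\dots$ in the ball $|y|\le b$ of $\R^m$, their \emph{row} is the closed set $\bigcup_i\big(Q_i+(3bi,0,\dots,0)\big)$. It equals $K^\iota$ for a set $K\in\mathcal K_m$ that depends continuously on the $Q_i$. A homeomorphism at infinity between two rows maps every sufficiently distant component onto a component. Hence the rows of two constant sequences $Q$ and $Q'$ are homeomorphic at infinity iff $Q$ and $Q'$ are homeomorphic.

\medskip\noindent\emph{Beads.} Let $\prec$ be a linear order on $\N=\{1,2,\dots\}$. Put $x_j=\sum_{i\prec j}2^{-i}$ and $J_j=(x_j,x_j+2^{-j})$. These intervals are disjoint and ordered as $\prec$. Their total length is $1$, so their union is dense in $[0,1]$. Let $\Delta_j$ be the open disc with diameter $J_j\times\{0\}$, and set
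\[
Q_\prec=\big([-1,1]\times\{0\}\big)\cup\bigcup_j\cl\Delta_j\subset\R^2 .
\]
This continuum depends continuously on $\prec$. \emph{Two such continua are homeomorphic iff the orders are isomorphic.}

Indeed, an isomorphism gives an increasing affine map between corresponding intervals. This extends to a homeomorphism of $[-1,1]$, and to the discs by similarities. Conversely, by invariance of domain a homeomorphism preserves the interior $\bigcup_j\Delta_j$. So it permutes the discs and preserves the free arc $[-1,0)\times\{0\}$. It respects the order, since for $i\ne j$ we have $i\prec j$ iff every path in $Q_\prec$ from the free arc to $\Delta_j$ meets $\cl\Delta_i$.

\stmt{Corollary 1.} \emph{In each family of Theorem 1, and so in every dimension $N\ge23$, both graph isomorphism and $E_1$ are Borel reducible to the relation $X_c\sim X_{c'}$. This relation is therefore not Borel, and is not Borel reducible to the orbit relation of any Borel action of a Polish group.}

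\pf For graph isomorphism, use (FS) and the row of the constant sequence $Q_\prec$.

For $E_1$, use (FS) to choose pairwise non-isomorphic orders $\prec_{i,x}$, where $i\in\N$ and $x$ lies in the Cantor set, in a Borel way. To a sequence $(x_i)$ assign the row of the continua $Q_{\prec_{i,x_i}}$. Each component determines the pair $(i,x_i)$. So two such rows are homeomorphic at infinity iff the sequences eventually agree.

Now apply Theorem 1 b), (FS) and (KL). \done

\stmt{Corollary 2.} \emph{Let $M\subset\R^n$ be compact and nonvoid, for instance a compact manifold. Conjugacy of homeomorphisms of $M$ is Borel reducible to topological equivalence in the family of Theorem 1 with $m=2n+7$. There is no Borel reduction in the opposite direction.}

\pf The last claim follows from Corollary 1. For the first, it suffices to assign to each homeomorphism $\phi$, continuously, a continuum $T_\phi$ in a fixed ball of $\R^{2n+7}$ whose topological type is a complete conjugacy invariant.

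For $x\in M$ define a path $\gamma_x:[0,2]\to\R^{2n+3}$ by setting, for $0\le t\le1$,
\begin{align*}
\gamma_x(t)&=(tx,\ 0,\ t,\ 0,\ 0),\\
\gamma_x(1+t)&=\big((1-t)x+t\phi(x),\ t(1-t)x,\ 1,\ t(1-t),\ t^2(1-t)\big).
\end{align*}
The only coincidences among these points are $\gamma_x(0)=0$ and $\gamma_x(2)=\gamma_{\phi(x)}(1)$. Fix a sequence $x_j$ in $M$ that clusters at every point of $M$. The $j$-th \emph{hair} consists of the arc $\ell_j(t)=(\gamma_{x_j}(t),t/j,t/j^2)$, $0<t\le2$, and a circle of radius $1/j$ attached at $\ell_j(1)$ in two further coordinates. Let $T_\phi$ be the union of the paths $\gamma_x$ and the hairs.

Suppose $h\phi=\phi'h$. Lemma 6 gives a permutation $\sigma$ with $|h(x_j)-x_{\sigma(j)}|\to0$. The rules $\gamma_x(t)\mapsto\gamma'_{h(x)}(t)$ and $\ell_j(t)\mapsto\ell'_{\sigma(j)}(t)$, extended to the circles by similarities, define a homeomorphism $T_\phi\to T_{\phi'}$.

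Conversely, each hair is open and closed in $T_\phi\setminus\{0\}$, and the hairs accumulate at every point of the paths $\gamma_x$. So the hairs are the components of the largest locally connected open subset of $T_\phi$. The $j$-th hair has one branch point $\ell_j(1)$ and one end point $\ell_j(2)$. A homeomorphism $T_\phi\to T_{\phi'}$ therefore permutes these pairs of points. The cluster points of the pairs form the graph of $\phi$ on the copy $\{\gamma_x(1):x\in M\}$ of $M$. So the homeomorphism restricts to a conjugacy on that copy. \done

\head{4. SPECIAL ORBITAL STRUCTURES.}

Fix integers $l',m',r\ge1$. Let $P=\R^{l'}\times\R^{m'}$, with points $v=(s,y)$, and let $H=\{s=0\}\subset P$. Let
\[
L=P\times\C^r\times\R\times\R,\qquad\text{with points }p=(v,\zeta,\eta,I).
\]
We identify $v\in P$ with $(v,0,0,0)\in L$.

\stmt{4.1 Cut flows.} A \emph{marking} is a continuous function $f:P\times\R\to[0,\infty)$ with $f(v,I)>0$ whenever $I\neq0$. It determines three closed, nowhere dense subsets of $L$:
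\[
A_f=\{\zeta=0,\ \eta=f(v,I)\},\qquad B=\{\eta=0\},\qquad Z=\{v\in H,\ \zeta=0\}.
\]
For $p\in Z$ put $T_p=\R$. For $p\notin Z$, let $T_p\subset\{-1,1\}$ contain $-1$ iff $p\in A_f$, and $1$ iff $p\in B$. Define
\[
\Gamma(d)=\begin{cases}\{d+\pi/2\}&d>0,\\ \{-\pi/2,\ \pi/2\}&d=0,\\ \{d-\pi/2\}&d<0,\end{cases}
\qquad\qquad C_p=\bigcup_{t\in T_p}\Gamma(t-I).
\]
The set
\[
\Omega_f=\{(\tau,p)\in\R\times L:\ \tau\notin C_p\}
\]
is open and contains $\{0\}\times L$. The \emph{cut flow} of $f$ has as its orbits the maximal vertical intervals of $\Omega_f$, oriented by increasing $\tau$. Every orbit tends to the point at infinity of $\Omega_f$ at both ends. Over a point of $Z$ there is a single orbit, $|\tau|<\pi/2$.

\stmt{4.2 Bridges.} A \emph{bridge} is an orbit that has another orbit above it, and another below it, on the same vertical line. Put
\[
D_f=\{v\in P\setminus H:\ f(v,0)=0\}.
\]
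Since $(A_f\cap B)\setminus Z=D_f$, there is exactly one bridge over each of the following points, and there are no others:

i) $p\in A_f\setminus Z$ with $I=-1$, where the bridge is $|\tau|<\pi/2$;

ii) $p\in B\setminus Z$ with $I=1$, where the bridge is $|\tau|<\pi/2$;

iii) $p=v\in D_f$, where $I=0$ and the bridge is $\gamma_v=\{|\tau|<1+\pi/2\}$.

\smallskip\noindent
The bridge over $p$ always contains $(0,p)$. Bridges of types i) and ii) are never isolated among bridges. If $D_f$ is discrete, every bridge of type iii) is isolated.

\head{5. LEMMAS.}

The first two lemmas determine what a cut flow remembers at infinity.

\stmt{Lemma 1.} \emph{If the zero sets of two markings $f,f'$ differ by a bounded set, then $\Omega_f$ and $\Omega_{f'}$ are equivalent at infinity.}

\pf Choose a continuous $\kappa:P\times\R\to[0,1/2]$, with compact support in $\{|I|<1\}$, that is positive on the symmetric difference of the two zero sets. Then $F=f+\kappa$ and $F'=f'+\kappa$ have the same zeros. All the maps of $L$ below change only the coordinate $\eta$, so they preserve $Z$ and $I$.

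Define $h^+$ by
\[
\eta\longmapsto\begin{cases}\eta&\eta\le0,\\ \eta F'/F&0<\eta<F,\\ \eta+F'-F&\eta\ge F.\end{cases}
\]
It is continuous at common zeros of $F$ and $F'$, because the middle expression lies between $0$ and $F'$. Its inverse has the same form. So $h^+$ is a homeomorphism with $h^+(B)=B$ and $h^+(A_F)=A_{F'}$.

Define $k$ by $\eta\mapsto\eta+\kappa\max(0,1-|\zeta|-|\eta-f|)$. Since $\kappa\le1/2$, this is a homeomorphism. It has compact support in $\{|I|<1\}$, and $k(A_f)=A_F$. Define $k'$ from $f'$ in the same way, and put $h^-=k'^{-1}h^+k$. Then $h^-(A_f)=A_{f'}$. Also $h^-=h^+$ outside the compact set
\[
\Sigma=\operatorname{supp}k\ \cup\ (h^+)^{-1}(\operatorname{supp}k')\ \subset\ \{|I|<1\}.
\]
In particular $h^+(\Sigma)=h^-(\Sigma)=:\Sigma'$.

Put $\Psi(\tau,p)=(\tau,h^\pm(p))$ for $\pm\tau\ge0$. This is a homeomorphism from the complement of $\{0\}\times\Sigma$ in $\R\times L$ onto the complement of $\{0\}\times\Sigma'$. It preserves vertical segments and their orientation.

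It also matches the cuts. For $p\notin\Sigma$, the point $h^+(p)=h^-(p)$ belongs to $A_{f'}$, $B$, $Z$ exactly when $p$ belongs to $A_f$, $B$, $Z$, respectively. For $p\in\Sigma$ we have $|I|<1$. The negative part of $C_p$ then depends only on $I$ and on membership in $A_f$ and $Z$, which $h^-$ respects. The positive part depends only on $I$ and on membership in $B$ and $Z$, which $h^+$ respects.

So $\Psi$ maps $\Omega_f\setminus(\{0\}\times\Sigma)$ onto $\Omega_{f'}\setminus(\{0\}\times\Sigma')$. The two removed sets are compact, and a sequence accumulates on the first iff its image accumulates on the second. Hence $\Psi$ extends to the points at infinity. \done

\stmt{Lemma 2.} \emph{Suppose that $D=D_f$ and $D'=D_{f'}$ are discrete, and that $\Omega_f$ and $\Omega_{f'}$ are equivalent at infinity. Then $(\cl D)\setminus D\approx(\cl D')\setminus D'$.}

\pf Let $\Psi:U\to U'$ be an equivalence, where $U\subset\Omega_f$ and $U'\subset\Omega_{f'}$ have compact complements. Call the maximal vertical intervals of $U$ its \emph{leaves}. A leaf is a whole orbit iff it tends to infinity at both ends, so $\Psi$ preserves this property.

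For distinct leaves, write $\gamma<\gamma'$ if there are vertical segments in $U$ whose lower ends converge to a point of $\gamma$ and whose upper ends converge to a point of $\gamma'$. This relation is preserved by $\Psi$. It implies that $\gamma'$ lies above $\gamma$ on the same vertical line. Let $\mathcal B(U)$ be the set of whole orbits $\gamma\subset U$ such that $\gamma^-<\gamma<\gamma^+$ for some leaves $\gamma^\pm$. Then $\Psi$ maps $\mathcal B(U)$ onto $\mathcal B(U')$.

Every member of $\mathcal B(U)$ is a bridge. Conversely, a bridge over a sufficiently distant point $p$ belongs to $\mathcal B(U)$. Indeed $A_f\cup B\cup Z$ is nowhere dense, so $p$ is a limit of points $p_j$ with $\R\times\{p_j\}\subset U$.

Let $v\in D$ be distant. Then $\Psi(\gamma_v)$ is a bridge, over some point $\varphi(v)\in L$. As $v\to\infty$, the orbit $\gamma_v$ eventually avoids any given compact set, and so does its image. The image contains $(0,\varphi(v))$, and $\{0\}\times L\subset\Omega_{f'}$. Therefore $\varphi(v)\to\infty$.

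For distant $v$, all bridges near $\Psi(\gamma_v)$ thus belong to $\mathcal B(U')$. Since $\gamma_v$ is isolated in $\mathcal B(U)$, its image is an isolated bridge. By 4.2, $\varphi(v)\in D'$.

Now $\varphi(v)$ is the $L$-component of $\Psi(0,v)$. This formula extends $\varphi$ continuously to the distant points of $\cl D$, with values in $\cl D'$, and still $\varphi(v)\to\infty$ as $v\to\infty$. Define $\varphi'$ from $\Psi^{-1}$ in the same way. The two maps are mutually inverse on distant points of $D$ and $D'$, hence on distant points of the closures. As they exchange $D$ and $D'$, they also exchange $(\cl D)\setminus D$ and $(\cl D')\setminus D'$ near infinity. \done

For a trigonometric set $E$ we write
\[
D(E)=\{(\iota(a),y):\ (a,y)\in E,\ a\ne0\}.
\]
If $E$ is sparse, then $D(E)$ is discrete and $(\cl D(E))\setminus D(E)=\{0\}\times\Lim E$. We regard $\R^l\times\R^m$ as a subspace of $P=\R^{l'}\times\R^{m'}$ by adding zero coordinates to each factor.

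\stmt{Lemma 3.} \emph{Let $E,E'\subset\R^l\times\R^m$ be sparse, with $\Lim E\approx\Lim E'$. Let $m'=2m$ and $l'\ge2l+2m$. Then there is a homeomorphism $g$ of $P$ such that $g(H)=H$ and $g(D(E))$ differs from $D(E')$ by a bounded set.}

\medskip
The proof is given in Section 8. The next lemma produces the polynomial vector fields.

\stmt{Lemma 4.} \emph{Let $E_c$ be a trigonometric family of type $(l',m',r)$, and let $N=l'+m'+2r+3$. There is a polynomial family $V_c$ on $\R^N$, without zeros, such that for each $c$:}

a) \emph{a homeomorphism $\R^N\to\Omega_{f_c}$ takes the oriented orbits of $V_c$ onto those of the cut flow of a marking $f_c$;}

b) \emph{the zero set of $f_c$ is $(H\cup D(E_c))\times\{0\}$.}

\noindent\emph{If $G$ and the $\omega_j$ have integer coefficients, so does $V_c$.}

\pf We use coordinates $(t,v,z,\xi,u)\in\R\times P\times\C^r\times\R\times\R$, and omit the index $c$. Choose an integer $\nu$ larger than the degrees of $G$ and of all the $\omega_j$. Write $\mathbf 1=(1,\dots,1)\in\C^r$, and put
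\[
\epsilon=|s|^2,\qquad \rho=r\epsilon^2+|z|^2,\qquad \chi(I)=\frac{I^2}{1+I^2},
\]
\[
\lambda_j=\frac12\Big(\frac{2r\epsilon^2}{\rho}\Big)^{\nu}\omega_j(s/\epsilon),\qquad
\widehat G(v,z)=\epsilon^\nu\,G(s/\epsilon,\ y,\ z/\epsilon).
\]
Both $\rho^\nu\lambda_j$ and $\widehat G$ are polynomials, and $\widehat G=0$ where $s=0$.

\medskip\noindent\emph{Step 1: the oscillators.} For now let $I$ be a real parameter. On the part $\rho>0$ of the space of $(t,v,z,\xi)$, let $W$ be the vector field
\[
\dot t=1,\qquad \dot v=0,\qquad \dot z_j=i\lambda_jz_j,\qquad \dot\xi=\chi(I).
\]
It preserves $|z|$, hence also $\rho$ and the $\lambda_j$. Its flow rotates each $z_j$ and translates $t$ and $\xi$. Since $|z|$ is preserved and $z=0$ on $\{\rho=0\}$, this flow extends continuously to $\{\rho=0\}$, jointly in time and in $I$.

Let $(z^\pm,\xi^\pm)$ be the values of $(z,\xi)$ at $t=\pm1$ along the orbit of a point. Define
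\begin{equation}\label{p}
p=(v,\zeta,\eta,I),\qquad \zeta=z^--\epsilon\mathbf 1,\qquad \eta=\xi^++\widehat G(v,z^+).
\end{equation}
From $p$ one recovers continuously $z^-$, then $z^+$, then $\xi^+$. So $(t,v,z,\xi,I)\mapsto(t,p)$ is a homeomorphism onto $\R\times L$. It turns the flow of $W$ into translation in $t$. The set $\{\rho=0\}$ becomes $\R\times Z$.

Suppose $\zeta=0$ and $s\ne0$, and put $a=\iota(s)$. Then $\rho=2r\epsilon^2$, so $\lambda_j=\omega_j(a)/2$ and $z^+_j=\epsilon e^{i\omega_j(a)}$. Also $\xi^+=\xi^-+2\chi(I)$. Hence on $\{\zeta=0\}$ we have $\eta=\xi^-+f(v,I)$, where
\[
f(v,I)=\begin{cases}2\chi(I)+\epsilon^\nu G\big(a,y,e^{i\omega_1(a)},\dots,e^{i\omega_r(a)}\big)&s\ne0,\\ 2\chi(I)&s=0.\end{cases}
\]
This function is continuous, being $2\chi(I)+\widehat G(v,z^+)$ evaluated at $\zeta=0$. It is a marking and satisfies b).

\medskip\noindent\emph{Step 2: where to cut.} Put
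\[
q_1=\big((t+1)^2+|z-\epsilon\mathbf 1|^2+\xi^2\big)\big((t-1)^2+(\xi+\widehat G)^2\big),
\]
\[
\Lambda=1+c^2+t^2+|v|^2+|z|^2+\xi^2,\qquad q=\frac{\rho^\nu q_1}{\beta\Lambda^\delta},\qquad w=q^2,
\]
with positive integers $\delta,\beta$ to be chosen. In the coordinates $(t,p)$, the first factor of $q_1$ vanishes exactly on $\{-1\}\times A_f$, and the second exactly on $\{1\}\times B$. Therefore
\begin{equation}\label{zeros}
w(t,p)=0\iff t\in T_p .\end{equation}

We have $W\rho=0$ and $|W\Lambda|\le2|t|+2|\xi|\le2\Lambda$. Hence
\[
|Wq|\le\frac{|\rho^\nu Wq_1|+2\delta\rho^\nu q_1}{\beta\Lambda^\delta}.
\]
Here $\rho^\nu Wq_1$ is a polynomial in $c,t,v,z,\xi$ and $\chi(I)\in[0,1]$. Choosing first $\delta$ and then $\beta$ large, we obtain for all $c$ and $I$
\begin{equation}\label{lip}
|Wq|\le1 .
\end{equation}

\medskip\noindent\emph{Step 3: the vector field.} On $\R^N$ define
\[
X=w\,W+(1-u\,Ww)\,\frac{\partial}{\partial u},\qquad\text{substituting}\quad I=t-uw .
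\]
The substitution is made after $Ww=2q\,Wq$ has been computed. It is not circular, since $w$ involves neither $I$ nor $u$.

The factor $\rho^\nu$ in $q$ cancels the poles of $W$. So $X$ is a rational field whose denominators are positive everywhere. It has no zeros: $Xt=w$, and $X=\partial/\partial u$ where $w=0$. Let $V_c$ be $X$ multiplied by a common positive denominator. It has the same oriented orbits as $X$, and has integer coefficients when the data do.

The function $I$ is a first integral, because
\[
XI=w-(1-u\,Ww)\,w-u\,w\,Ww=0 .
\]
It follows that \eqref{p}, with $I=t-uw$, defines a continuous map $\Pi:\R^N\to L$ that is constant on the orbits of $X$. Its fibre over $p$ is identified with
\begin{equation}\label{fibre}
\{(t,u):\ t-I=u\,w(t,p)\}.
\end{equation}

\medskip\noindent\emph{Step 4: the normal form.} Put $\tau=t-I+\arctan u$. By \eqref{lip},
\[
(1+u^2)\,X\tau=(1+u^2)q^2+1-2uq\,Wq\ \ge\ q^2+(1-|u|q)^2>0 .
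\]
We claim that $\tau$ maps the fibre \eqref{fibre} bijectively onto $\R\setminus C_p$.

If $p\in Z$, the fibre is the line $t=I$, and its image is $(-\pi/2,\pi/2)$, as required.

Let $p\notin Z$, and write $d=t-I$. By \eqref{zeros}, the fibre consists of the graph $u=d/w$ over $\R\setminus T_p$, together with the line $t=I$ when $I\in T_p$. On each branch of the graph, $Xd=w>0$ and $X\tau>0$. So
\[
\tau=d+\arctan(d/w)
\]
increases strictly with $d$ on each branch. It tends to $\pm\infty$ as $d\to\pm\infty$. At a point of $T_p$ with $d\ne0$, both one-sided limits of $\tau$ equal $d+\frac\pi2\operatorname{sign}d$, and this single value is omitted. If $I\in T_p$, then \eqref{lip} gives $w\le d^2$. So $\tau\to\pm\pi/2$ as $d\to0^\pm$, and the line $t=I$ fills the interval $(-\pi/2,\pi/2)$. The omitted values are exactly $C_p$, which proves the claim.

Thus $(\tau,\Pi):\R^N\to\Omega_f$ is a continuous bijection between manifolds of dimension $N$. It is a homeomorphism by invariance of domain. Each orbit of $X$ is mapped increasingly onto an open vertical interval. These intervals partition $\Omega_f$, so by connectedness they are the maximal ones. \done

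\head{6. THE MAIN THEOREM.}

\stmt{Theorem 3.} \emph{Let $E_c$ be a trigonometric family of type $(l,m,r)$, and let $N\ge2l+4m+2r+3$. There is a polynomial family $X_c$ on $\R^N$ such that:}

a) \emph{each $X_c$ vanishes only at the origin, and all its bounded half-orbits tend to the origin;}

b) \emph{whenever $E_c$ and $E_{c'}$ are sparse,}
\[
X_c\sim X_{c'}\iff\Lim E_c\approx\Lim E_{c'} .
\]
\emph{If $G$ and the $\omega_j$ have integer coefficients, so does $X_c$.}

\medskip\noindent\emph{Synopsis:} Lemma 4 and an inversion replace the germ of $X_c$ by a cut flow near infinity. Lemma 2 reads the limit set from the cut flow. Lemmas 3 and 1 show that nothing else can be read from it.

\pf Put $m'=2m$ and $l'=N-m'-2r-3$, so that $l'\ge2l+2m$. Adding the squares of the new variables to $G$ makes $E_c$ a family of type $(l',m',r)$. Let $V_c$ and $f_c$ be given by Lemma 4, and set $X_c=V_c^\iota$, with one degree bound $d$ for all $c$.

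Every orbit of $V_c$ tends to infinity at both ends, which gives a). Moreover, $X_c\sim X_{c'}$ iff $\Omega_{f_c}$ and $\Omega_{f_{c'}}$ are equivalent at infinity. By Lemma 4 b), $D_{f_c}=D(E_c)$.

Let $E_c$ and $E_{c'}$ be sparse. If $X_c\sim X_{c'}$, then Lemma 2 gives $\Lim E_c\approx\Lim E_{c'}$.

Conversely, suppose $\Lim E_c\approx\Lim E_{c'}$. Take $g$ from Lemma 3 and put $f(v,I)=f_{c'}(g(v),I)$. Since $g(H)=H$, applying $g$ to the coordinate $v$ identifies the cut flow of $f$ with that of $f_{c'}$. The zero set of $f$ is
\[
\big(H\cup g^{-1}(D(E_{c'}))\big)\times\{0\},
\]
which differs from the zero set of $f_c$ by a bounded set. By Lemma 1, $\Omega_f$ and $\Omega_{f_c}$ are equivalent at infinity. Hence $X_c\sim X_{c'}$.\hfill\emph{Q.E.D.}

\medskip\noindent\emph{Remark.} By a), an orbit that stays near the origin tends to it in both directions. After a time change that makes the field complete, the singular point is therefore isolated from minimal sets and stagnant, with no orbit of infinite height nearby. This is case 3 of \cite[Theorem 1]{T}.

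\head{7. REALIZATIONS. PROOFS OF THEOREMS 1 AND 2.}

It remains to realize prescribed closed sets as limit sets.

\stmt{7.1 Proof of Theorem 1.} Put $n_i=2^{(m+1)^i}$ for $i\ge1$, so that $n_{i+1}=n_i^{m+1}$. Let $\alpha=\sum_i1/n_i$. Define $E_c\subset\R^2\times\R^m$ by the equations
\[
\sin(\pi a_1^2)=0,\qquad a_1^{4m}\sin^2(\pi\alpha a_1^2)+a_2^2=16,
\]
\[
y_j\cos(\pi ca_1^{2j})=\sin(\pi ca_1^{2j})\qquad(1\le j\le m).
\]
This family has type $(2,m,m+2)$, so Theorem 3 applies for $N\ge6m+11$.

The first two equations can be solved exactly when $k=a_1^2$ is an integer with
\begin{equation}\label{sel}
k^m\,|\sin\pi\alpha k|\le4 .
\end{equation}
Each such $k$ gives at most four points of $E_c$, all with $y_j=\tan(\pi ck^j)$.

\medskip\noindent Claim 1. \emph{A large integer $k$ satisfies \eqref{sel} iff it is one of the $n_i$.}

\smallskip
Let $\alpha_i=\sum_{j\le i}1/n_j$. This fraction has reduced denominator $n_i$, and $1/n_{i+1}<\alpha-\alpha_i<2/n_{i+1}$. In fact $n_{i+1}(\alpha-\alpha_i)\to1$, so $n_i^m|\sin\pi\alpha n_i|\to\pi<4$.

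Conversely, let $k$ satisfy \eqref{sel}, with $n_i\le k<n_{i+1}$. The integer $b$ nearest to $\alpha k$ satisfies $|\alpha-b/k|\le2k^{-m-1}$. If $b/k=\alpha_i$, then $k$ is a multiple of $n_i$ and $k^{m+1}<2n_i^{m+1}$, so $k=n_i$. Otherwise
\[
\frac1{kn_i}\le\Big|\frac bk-\alpha_i\Big|\le\frac4{n_{i+1}},\qquad\text{so}\quad k\ge\frac{n_i^m}4 .
\]
Also $b/k\ne\alpha_{i+1}$, because $k<n_{i+1}$. Hence
\[
\frac1{kn_{i+1}}\le\Big|\frac bk-\alpha_{i+1}\Big|\le\frac4{k^{m+1}},\qquad\text{so}\quad k^m\le4n_i^{m+1}.
\]
Since $m^2>m+1$, these two bounds are incompatible for large $i$. The claim is proved.

\medskip\noindent Claim 2. \emph{There is a Borel map $K\mapsto c(K)\in[0,1]$ such that $E_{c(K)}$ is sparse and $\Lim E_{c(K)}=K^\iota$.}

\smallskip
Fix open balls $B_1,B_2,\dots$ in $\R^m$, with radii tending to $0$, that cover every point infinitely often. Define $\vartheta_i=(\vartheta_{i1},\dots,\vartheta_{im})\in[0,1)^m$ as follows. If $i$ is even and $B_{i/2}$ meets $K^\iota$, let $(\tan\pi\vartheta_{ij})_j$ be the centre of $B_{i/2}$. Otherwise let $\vartheta_{ij}=1/2$ for all $j$. Put
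\[
c=c(K)=\sum_{i\ge1}\ \sum_{j=1}^m\ \lfloor n_i\vartheta_{ij}\rfloor\,n_i^{-j-1}.
\]
Each term is a Borel function of $K$, and the terms occupy consecutive blocks of binary digits of $c$.

After multiplication by $n_i^j$, the terms before the one with index $(i,j)$ become integers, and the terms after it contribute at most $1/n_i$. Hence $cn_i^j$ lies within $1/n_i$ of $\vartheta_{ij}$, modulo $1$. For odd $i$ the blocks are $10\dots0$, so $c$ is not a dyadic rational. Therefore the points
\[
y^{(i)}=\big(\tan\pi cn_i^j\big)_{1\le j\le m}
\]
are all defined. They tend to infinity along odd $i$.

A subsequence of $(y^{(i)})$ converges to a point $y\in\R^m$ iff, eventually along it, $i$ is even, $B_{i/2}$ meets $K^\iota$, and the centres converge to $y$. So the cluster points of $(y^{(i)})$ in $\R^m$ are exactly the points of $K^\iota$. With Claim 1, this proves Claim 2.

\medskip
By Theorem 3, $X_{c(K)}\sim X_{c(K')}$ iff $K^\iota\approx K'^\iota$, that is, iff the two germs are homeomorphic. \done

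\stmt{7.2 Proof of Theorem 2.} Take the orders $\prec_k$ of (GK). Let $Y_k\subset\R^2$ be the row of the constant sequence $Q_{\prec_k}$, with $b=1$. By Section 3, $Y_k\approx Y_{k'}$ iff $\prec_k$ and $\prec_{k'}$ are isomorphic.

The end points of the intervals $J_j$ are computable real numbers, uniformly in $k$ and $j$. Consider the integer quadruples $(k,a_0,a_1,a_2)$, $k\ge1$, for which the point $(a_1,a_2)/(1+a_0^2)$ lies in one of the open discs or free arcs of $Y_k$. They form a computably enumerable set, and for each $k$ the corresponding points are dense in $Y_k$.

By (M), this set is the projection of the integer zeros of an integer polynomial $F(k,a_0,\dots,a_h)$. We may assume that $h\ge3$ and that $F$ does not involve $a_h$. Every quadruple then has infinitely many preimages. In the variables $(a_0,\dots,a_h,b_1,b_2)$ and $y\in\R^2$, define $E_c$ by
\[
\sin b_1=0,\qquad (b_1-3)^2+b_2^2=1,\qquad \sin(b_1a_j)=0\quad(0\le j\le h),
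\]
\[
F(c,a_0,\dots,a_h)=0,\qquad (1+a_0^2)\,y_j=a_j\quad(j=1,2).
\]
All coefficients are integers. The first line forces $b_1=\pi$, leaves two values of $b_2$, and makes the $a_j$ integers. So $E_k$ is sparse and $\Lim E_k=Y_k$ for every $k\in\N$.

By Theorem 3, $X_k\sim X_{k'}$ iff $\prec_k$ and $\prec_{k'}$ are isomorphic. The result follows from (GK). \done

\noindent\emph{Remark.} We have not tried to minimize the dimension or the degree. Whether Corollary 1 already holds in dimension three, or for quadratic fields, is left open.

\head{8. TWO TOPOLOGICAL LEMMAS. PROOF OF LEMMA 3.}

The short proofs of the two classical lemmas are included for completeness.

\stmt{Lemma 5} (Klee \cite{Kl}). \emph{Let $\varphi:F\to F'$ be a homeomorphism between closed subsets of $\R^n$. There is a homeomorphism of $\R^n\times\R^n$ that sends $(x,0)$ to $(\varphi(x),0)$ for all $x\in F$.}

\pf Extend $\varphi$ and $\varphi^{-1}$ to continuous maps $\varphi_1,\varphi_2:\R^n\to\R^n$. Apply $(x,x')\mapsto(x,x'+\varphi_1(x))$, then $(x,x')\mapsto(x-\varphi_2(x'),x')$, and then exchange the factors. \done

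\stmt{Lemma 6} (see \cite{P}). \emph{If two sequences $(x_j)$ and $(x'_j)$ in a compact metric space have the same set $S$ of cluster points, there is a permutation $\sigma$ of $\N$ with $\operatorname{dist}(x_j,x'_{\sigma(j)})\to0$.}

\pf Work alternately with the two sequences. At step $n$ take the first unmatched term $x$ of the current sequence. Match it with an unmatched term of the other sequence at distance less than $\operatorname{dist}(x,S)+1/n$. This is possible because every point of $S$ is a cluster point of that sequence. Every term is eventually matched. The distances tend to $0$ because both sequences approach $S$. \done

\noindent\emph{Proof of Lemma 3.} Write $D=D(E)$, $D'=D(E')$, $Y=\Lim E$ and $Y'=\Lim E'$. Identify $H$ with $\R^{2m}$. The sets $H$, $D$ and $D'$ lie in the subspace $P_0=\R^l\times\R^{2m}$ of $P$, and $\dim P\ge2\dim P_0$.

By Lemma 5 there is a homeomorphism $g_0$ of $H$ such that $g_0(Y)$ differs from $Y'$ by a bounded set. The map $(s,y)\mapsto(s,g_0(y))$ preserves $H$ and $P_0$. After applying it to $D$, we may assume that $Y$ and $Y'$ differ by a bounded set. Let $\Delta$ be the closure of their symmetric difference.

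If $\Delta\ne\emptyset$, add to both $D$ and $D'$ a bounded sequence in $P_0\setminus H$ whose set of cluster points is $\Delta\subset H$. Call the resulting sets $D_1$ and $D_1'$; if $\Delta=\emptyset$, they are just $D$ and $D'$. Both are countable and unbounded. In the sphere $P_0\cup\{\infty\}$ they have the same set of accumulation points, namely $Y\cup Y'\cup\{\infty\}$.

Lemma 6, applied in the spherical metric, gives a bijection $D_1\to D_1'$ whose displacements tend to $0$. Together with the identity of $H$, it defines a homeomorphism $H\cup D_1\to H\cup D_1'$ between closed subsets of $P_0$. By Lemma 5 this extends to a homeomorphism $g$ of $P$, acting as the identity in any surplus coordinates.

Then $g(H)=H$ and $g(D_1)=D_1'$. Since $D_1\setminus D$ and $D_1'\setminus D'$ are bounded, $g(D)$ differs from $D'$ by a bounded set. \done

\end{document}
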